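\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Mct}[2]{\mathcal{M}^{\mathrm{ct}}_{#1,#2}}
\newcommand{\Mrt}[2]{\mathcal{M}^{\mathrm{rt}}_{#1,#2}}
\newcommand{\Mbar}[2]{\overline{\mathcal{M}}_{#1,#2}}
\newcommand{\Srt}{S^{\mathrm{rt}}}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\theenumi}{\alph{enumi}}

\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}{Remark}

\title[Growth of tautological rings]{Exponential failure of the Gorenstein and Pixton conjectures in compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the tautological rings of the moduli spaces of curves of compact type grow with the genus. We show that imposing further relations, compatibly with the gluing and forgetful maps, strictly lowers the exponential growth rate. It follows that Poincar\'e duality and Pixton's relations both mispredict the dimension of the tautological cohomology by a factor exponential in the genus, in opposite directions.
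\end{abstract}

\maketitle

The tautological ring $R^*(\Mct{g}{n})$ and its image $RH^*(\Mct{g}{n})$ in cohomology are spanned by decorated boundary strata. They vanish above degree $2g-3+n$, and integration against $\lambda_g$ identifies that degree with $\Qq$ (\cite{GV}). Two descriptions of the relations have been proposed.

\begin{description}
\item[Poincar\'e duality] A class is zero as soon as it lies in the kernel of the pairing
\begin{equation}\label{eq:pairing}
R^k(\Mct{g}{n})\times R^{2g-3+n-k}(\Mct{g}{n})\to\Qq .
\end{equation}
This is the compact type form (\cite{FP1}) of Faber's Gorenstein conjecture (\cite{Fab}).
\item[Completeness] Every relation is one of Pixton's $3$-spin relations (\cite{Pix1}).
\end{description}

Cavalieri and Yang (\cite{CY}) showed that a one-dimensional top degree need not bring duality with it, and duality is now known to fail on $\Mct{g}{n}$. This leaves open whether either description is at least approximately right. We prove that neither is.

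Consider the chain of surjections
\begin{equation}\label{eq:chain}
P_{g,n}\longrightarrow R^*(\Mct{g}{n})\longrightarrow RH^*(\Mct{g}{n})\longrightarrow N_{g,n}.
\end{equation}
Here $P_{g,n}$ is the ring presented by Pixton's relations, and $N_{g,n}$ is the quotient of $RH^*(\Mbar{g}{n})$ by the annihilator of $\lambda_g$. All rings are graded by complex codimension. The rank of \eqref{eq:pairing} is at most $\dim N^k_{g,n}$. Each of $P$, $RH$ and $N$ is a \emph{system}: a family of quotients of the strata algebras on which the tautological operations are defined (Def.~\ref{def:system}). Our main result concerns arbitrary systems.

\begin{proposition}\label{prop:growth}
Let $A$ be a system.
\begin{enumerate}
\item\label{part:exists} There is a concave function $\phi_A\colon(0,2)\to(0,\infty)$ such that, for every fixed $n\geq0$,
\[
\tfrac1g\log\dim A^k_{g,n}\longrightarrow\phi_A(\theta)\qquad\text{as $g\to\infty$ and $k/g\to\theta\in(0,2)$.}
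\]
\item\label{part:strict} Let $B$ be a system which is a quotient of $A$, with $B_{g,n}\neq A_{g,n}$ for at least one pair $(g,n)$ with $n\geq1$. Then $\phi_B(\theta)<\phi_A(\theta)$ for every $\theta\in(0,2)$.
\end{enumerate}
\end{proposition}

In the next two statements $n\geq0$ and $\epsilon>0$ are fixed.

\begin{proposition}\label{prop:duality}
There is a constant $c>0$ such that, for $g\gg0$ and $\epsilon g\leq k\leq(2-\epsilon)g$,
\[
\dim N^k_{g,n}\leq e^{-cg}\dim RH^k(\Mct{g}{n}).
\]
In particular the kernel of \eqref{eq:pairing} makes up all but an exponentially small fraction of the tautological group, in Chow and in cohomology.
\end{proposition}

\begin{proposition}\label{prop:pixton}
There is a constant $c>0$ such that, for $g\gg0$ and $\epsilon g\leq k\leq(2-\epsilon)g$,
\[
\dim RH^k(\Mct{g}{n})\leq e^{-cg}\dim P^k_{g,n}.
\]
\end{proposition}

Duality holds on $\Mct{g}{n}$ for $g=0$ by Keel (\cite{Keel}) and for $g=1$ by Tavakol (\cite{Tav}). Petersen (\cite{Pet}) disproved it on $\Mct{2}{8}$, and we use his theorem. The closest earlier result is due to Canning, Larson and Schmitt (\cite{CLS}), who show that the kernel is nonzero whenever $g\geq2$ and $2g+n\geq12$. They also verify completeness in several cases where duality fails. Duality fails for stable curves by Petersen--Tommasi and Canning (\cite{PT,Can}), and for $\mathcal M_{25}$ by Pixton (\cite{Pix2}). Completeness has recently been disproved on $\Mbar{g}{n}$, both in genus $10^{60}$ (\cite{OAI}) and, in cohomology, on $\Mbar{2}{14}$ (\cite{CKP}). These results exhibit a discrepancy, but do not compare its size with that of the ring.

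\begin{remark}
Proposition~\ref{prop:duality} says that almost all tautological classes are annihilated by $\lambda_g$. Duality therefore cannot be recovered by pairing with non-tautological classes.
\end{remark}

\begin{remark}
In the given range of degrees, all groups in \eqref{eq:chain} are nonzero and have dimension $e^{O(g)}$. Both estimates are thus optimal up to the value of $c$, which we do not compute.
\end{remark}

\begin{remark}
Proposition~\ref{prop:pixton} is a statement about cohomology. It shows that at least one of the first two maps in \eqref{eq:chain} loses an exponential factor, and we do not decide which. Our methods say nothing about the Faber--Zagier conjecture on $\mathcal M_g$.
\end{remark}

\begin{remark}
Transporting a kernel class along gluing maps is the method of \cite{Can,CLS}. We insert such a class at a number of nodes proportional to $g$, and prove that enough of the resulting classes are independent. The counting is in the spirit of Kesten's pattern theorem (\cite{Kes}).
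\end{remark}

Notation is fixed in \S\ref{sec:background}. The two parts of Proposition~\ref{prop:growth} are proved in \S\ref{sec:growth} and \S\ref{sec:quotients}, and Propositions~\ref{prop:duality} and~\ref{prop:pixton} in \S\ref{sec:duality} and \S\ref{sec:pixton}.

\section{Background}\label{sec:background}

We work over $\mathbb C$ with rational coefficients. A \emph{decorated tree} is a stable tree with a monomial in the $\psi$ classes and the classes $\kappa_j$, $j\geq1$, at each vertex. Its degree is the number of edges plus the degrees of the monomials. It stands for the pushforward of the decoration under the gluing map, with no automorphism factor. The \emph{strata algebra} $S_{g,n}$ has as a basis the decorated trees of genus $g$ with $n$ markings. For a stable tree $\Gamma$ we write $S_\Gamma=\bigotimes_vS_{g(v),n(v)}$, and likewise for quotients of $S$.

The product, the gluing maps $\xi_{\Gamma*}$ and $\xi_\Gamma^*$, and the forgetful pushforward $\pi_*$ are defined on $S$ by the formulas which hold in cohomology (\cite[Appendix A]{GP}). In particular,
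\begin{equation}\label{eq:excess}
\xi_\Gamma^*\,\xi_{\Gamma'*}\,x=\sum_\Theta(\xi_{\Theta\to\Gamma})_*\Big(\xi_{\Theta\to\Gamma'}^*\,x\cdot\prod_e(-\psi'_e-\psi''_e)\Big).
\end{equation}
The sum is over isomorphism classes of stable trees $\Theta$ with contractions onto $\Gamma$ and $\Gamma'$ such that each edge survives in at least one of the two. The product is over the edges which survive in both.

\begin{definition}\label{def:system}
A \emph{system} is a family of graded quotient rings $A_{g,n}$ of $S_{g,n}$, zero in degrees above $3g-3+n$, to which the following descend: relabeling of the markings, the maps $\xi_{\Gamma*}$, $\xi_\Gamma^*$ and $\pi_*$, and the evaluation $x\mapsto\int_{\Mbar{g}{n}}\lambda_g\,x$.
\end{definition}

The rings $RH^*(\Mct{g}{n})$ form a system, by the K\"unneth formula. So do the rings $N_{g,n}$, because $\lambda_g$ restricts to $\bigotimes_v\lambda_{g(v)}$ on a tree and to zero on a graph with a cycle. The last map in \eqref{eq:chain} exists because a class on $\Mbar{g}{n}$ which vanishes on $\Mct{g}{n}$ is pushed forward from $\Mbar{g-1}{n+2}$ (\cite[Cor.~8.2.8]{Del}).

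We need only formal properties of Pixton's relations. They are elements $\mathcal R(g,d;\sigma,a_1,\dots,a_n)$ of degree $d$. Here $\sigma$ is a partition, no part of $\sigma$ and no $a_i\geq0$ is congruent to $2$ modulo $3$, and $3d-g-1-|\sigma|-\sum a_i$ is even and nonnegative. Permuting the markings permutes the $a_i$, and replacing $(d,a_i)$ by $(d+1,a_i+3)$ multiplies the relation by $\psi_i$. The relations hold in cohomology and in Chow (\cite{PPZ,Jan}). The ring $P_{g,n}$ is the quotient of $S_{g,n}$ by the span of all $\xi_{\Gamma*}(\bigotimes_v x_v)$ in which some $x_v$ is such a relation or has degree above $3g(v)-3+n(v)$. These spans are ideals, and are preserved by the operations above (\cite{Pix1}). Hence $P$ is a system.

In every system $\pi_*$ is surjective, by the dilaton equation. Thus
\begin{equation}\label{eq:forget}
\dim A^k_{g,n}\leq\dim A^{k+1}_{g,n+1}.
\end{equation}

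\begin{lemma}\label{le:integrals}
Let $A$ be a system.
\begin{enumerate}
\item Every monomial in the $\psi$ classes of degree at most $2g-3+n$ is nonzero in $A_{g,n}$, and $\dim A^1_{2,2}\geq2$.
\item The functional $\varepsilon(y)=\int_{\Mbar{5}{3}}\lambda_5\lambda_4\psi_1\psi_2\psi_3\,y$ is defined on $A_{5,3}$. It vanishes outside degree $3$ and on every tree with an edge, and $\varepsilon(\psi_1\psi_2\psi_3)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{FP2}, $\int\lambda_g\prod\psi_i^{k_i}=\binom{2g-3+n}{k_1,\dots,k_n}b_g$ with $b_g>0$. This gives the first claim of (a). It also shows that $\psi_1,\psi_2$ pair with $\psi_1^2,\psi_2^2$ on $\Mct22$ by the matrix $b_2\left(\begin{smallmatrix}1&3\\3&1\end{smallmatrix}\right)$.

In (b), the functional is defined because $\lambda_4$ is tautological. The class $\lambda_5\lambda_4$ vanishes on the strata with no vertex of genus $5$, and $\psi_1\psi_2\psi_3$ vanishes on the strata with a rational tail. Finally $\int\lambda_5\lambda_4\psi_1^2\psi_2^2\psi_3^2>0$ by Faber's intersection number formula (\cite{GeP,Giv}).
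\end{proof}

\section{Growth}\label{sec:growth}

Here we prove part (\ref{part:exists}) of Proposition~\ref{prop:growth}. Gluing two curves through an intermediate component of small genus is injective, because the $\psi$ classes of that component survive in the self-intersection. The dimensions are therefore supermultiplicative.

\begin{lemma}\label{le:glue}
Let $A$ be a system.
\begin{enumerate}
\item Suppose that $n_1\geq1$, and that $n_2\geq1$ or $g_2>g_1+2$. Then
\[
\dim A^{k_1+k_2+2}_{g_1+g_2+2,\,n_1+n_2}\geq\dim A^{k_1}_{g_1,n_1+1}\cdot\dim A^{k_2}_{g_2,n_2+1}.
\]
\item If $b\in\{2,3\}$, $g>b$ and $k_1\neq k_2$, then
\[
\dim A^{k_1+k_2+2}_{2g+b,\,0}\geq\dim A^{k_1}_{g,1}\cdot\dim A^{k_2}_{g,1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the chain of three vertices whose ends are the two given spaces. Its middle vertex is unmarked, of genus $2$ in (a) and of genus $b$ in (b).

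An edge divides a stable tree into two \emph{sides}. By stability, two distinct nested sides cannot have both the same genus and the same markings. In (a), fix a marking on the first vertex. Two sides avoiding it are nested or disjoint. They cannot be disjoint if they share a marking, or if each carries more than half of the genus. So a stable tree has at most one edge of each of the two types occurring in $\Gamma$. In (b), two sides of genus $g$ cannot cover the tree, so distinct ones are disjoint, and there are at most two of them.

In both cases the only tree in \eqref{eq:excess} for $\Gamma'=\Gamma$ is $\Theta=\Gamma$. It occurs once in (a), and twice in (b), where the ends may be exchanged. Take $x\otimes y$ of bidegree $(k_1,k_2)$. The component of $\xi_\Gamma^*\xi_{\Gamma*}(x\otimes1\otimes y)$ of tridegree $(k_1,2,k_2)$ is then $x\otimes\psi_1\psi_2\otimes y$. By Lemma~\ref{le:integrals}(a), the map $x\otimes y\mapsto\xi_{\Gamma*}(x\otimes1\otimes y)$ is injective.
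\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}(\ref{part:exists})]
For $g\geq3$ set $d(g,k)=\dim A^{k-2}_{g-2,2}$, and consider the points
\begin{equation}\label{eq:points}
\big(k/g,\ \tfrac1g\log d(g,k)\big),\qquad d(g,k)\neq0 .
\end{equation}
They form a bounded set, because a two-pointed decorated tree of genus and degree $O(g)$ can be encoded by a word of length $O(g)$ in a fixed alphabet. By Lemma~\ref{le:integrals}(a), $d(g,k)\geq1$ for $2\leq k\leq2g-3$, and $d(4,3)\geq2$. Let $\phi=\phi_A$ be the upper boundary of their convex hull over $(0,2)$. It is concave, nonnegative and positive at $3/4$. Hence it is continuous and positive.

Fix $\theta\in(0,2)$ and let $k/g\to\theta$. We prove the lower bound first, starting with $n=1$. Given $0<\delta<1$, choose finitely many points \eqref{eq:points}, with indices $(g_j,k_j)$, and a convex combination of them, with coefficients $c_j$, equal to $(\theta,y)$ for some $y>\phi(\theta)-\delta$. Put
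\[
m_j=\lfloor(1-\delta)c_jg/g_j\rfloor,\qquad g'=g-\sum m_jg_j,\qquad k'=k-\sum m_jk_j .
\]
Then $g'\sim\delta g$ and $k'\sim\delta\theta g$. For large $g$ we thus have $g'>\max g_j$ and $\psi_1^{k'}\neq0$ in $A_{g',1}$. Repeated use of Lemma~\ref{le:glue}(a) with $(n_1,n_2)=(1,0)$ gives
\[
\dim A^k_{g,1}\geq\prod_jd(g_j,k_j)^{m_j}=e^{(1-\delta)yg+O(1)}.
\]
This proves the lower bound for $n=1$. It follows for $n>1$ from \eqref{eq:forget}. For $n=0$ use Lemma~\ref{le:glue}(b) with $k_2-k_1\in\{1,2\}$.

For the upper bound let $\ell$ be a supporting line of $\phi$ at $\theta$. It lies on or above all the points \eqref{eq:points}. We claim that for each $n$
\begin{equation}\label{eq:upper}
\dim A^k_{g,n}\leq\exp\big(g\,\ell(k/g)+o(g)\big)\qquad\text{uniformly in $k$.}
\end{equation}
Note that $g\,\ell(k/g)$ is linear in $(g,k)$. The claim holds for $n=2$ by the choice of $\ell$, and for $n<2$ by \eqref{eq:forget}. For $n>2$ put $g_2=g+3$ and $k_2=\lfloor\theta g_2\rfloor$. Lemma~\ref{le:glue}(a) gives
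\[
\dim A^k_{g,n}\leq\dim A^{k+k_2+2}_{g+g_2+2,\,n-1}\big/\dim A^{k_2}_{g_2,1}.
\]
Now \eqref{eq:upper} follows by induction on $n$, using the lower bound for the denominator.
\end{proof}

\section{Growth of quotients}\label{sec:quotients}

Let $A\to B$ be as in part (\ref{part:strict}) of Proposition~\ref{prop:growth}. By part (\ref{part:exists}) we may work with one marking, which we regard as the root of every tree. The plan is to start from a basis of $B_{g,1}$ made of decorated trees, to cut some of their edges, and to insert at each cut a fixed class from the kernel of $A\to B$. Each insertion costs a bounded amount of genus and degree. We show that the resulting classes are independent in $A$, and that there are enough ways of cutting to outweigh the cost.

\subsection*{Inserting a class}

Choose $(h,r)$ with $r\geq1$ and $2h+r$ minimal such that $A_{h,r}\to B_{h,r}$ has a kernel. Let $\gamma\neq0$ be a homogeneous element of that kernel of maximal degree. Then
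\begin{equation}\label{eq:core}
\psi_i\gamma=0\ \text{ for all $i$},\qquad\xi_\Gamma^*\gamma=0\ \text{ for every $\Gamma$ with an edge.}
\end{equation}
The second equation holds because $A_\Gamma=B_\Gamma$, by minimality.

Let $\Gamma$ be a rooted stable tree with $m$ edges. We construct a tree $\Gamma^+$ by performing the following steps on each edge.
\begin{itemize}
\item Subdivide the edge by a trivalent vertex of genus $5$, the \emph{buffer}.
\item Join the third half-edge of the buffer to half-edge $1$ of a vertex of genus $h$ and valence $r$, the \emph{core}.
\item For $2\leq j\leq r$, join half-edge $j$ of the core to a leaf of genus $j$, a \emph{cap}.
\end{itemize}
For $x\in A_\Gamma$, let $x^+$ be the pushforward from $\Gamma^+$ of the class which is $x$ on the old vertices, $\gamma$ on each core, and $1$ on the buffers and caps. There are constants $u,v$, depending only on $\gamma$, such that $x^+\in A^{k+vm}_{g+um,1}$ when $\Gamma$ has genus $g$ and $x$ has degree $k-m$.

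Define spaces of coinvariants
\[
W_g=\bigoplus_\Gamma(B_\Gamma)_{\Aut\Gamma},\qquad W=\bigoplus_{g\geq1}W_g,
\]
where $\Gamma$ runs over the isomorphism classes of rooted stable trees of genus $g$.

\begin{lemma}\label{le:insert}
Let $x_i\in A_{\Gamma_i}$, where all $\Gamma_i$ have genus $g$ and $m$ edges. If the images of the $x_i$ in $W_g$ are linearly independent, then so are the classes $x_i^+\in A_{g+um,1}$.
\end{lemma}

\begin{proof}
Fix $\Gamma$ of genus $g$ with $m$ edges. Define a linear map $\rho_\Gamma$ on $A_{g+um,1}$ in three steps: apply $\xi_{\Gamma^+}^*$, pass from $A$ to $B$ at every vertex other than a core, and apply $\varepsilon$ at each buffer. We compute $\rho_\Gamma(x^+)$ by \eqref{eq:excess}, for $x\in A_{\Gamma'}$ and $\Gamma'$ of genus $g$ with $m$ edges. Let $\Theta$ be a tree which contributes. We use that the positive number $2g(w)-2+n(w)$ attached to a vertex $w$ is additive when edges are contracted.

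By \eqref{eq:core}, the preimage in $\Theta$ of a core of $\Gamma'^+$ is a single vertex $w$. Since $\gamma$ is zero in $B$, and gluing is defined on $B$, the vertex $w$ must map to a core of $\Gamma^+$. By additivity it is the entire preimage of that core. Both trees have $m$ cores. So their cores correspond bijectively, and all edges of $\Theta$ at the cores survive in both trees.

Follow the edge from $w$ toward the root, and let $w'$ be its other end. In each of the two trees, $w'$ maps to a buffer. By Lemma~\ref{le:integrals}(b), $w'$ is the entire preimage of the buffer of $\Gamma^+$. By additivity it is then the entire preimage of the buffer of $\Gamma'^+$. So the edges at the buffers also survive in both trees.

Every edge of $\Gamma^+$ or $\Gamma'^+$ meets a core or a buffer. Hence both contractions of $\Theta$ are isomorphisms. The caps of one core have distinct genera, so the contributing $\Theta$ correspond exactly to the isomorphisms $\alpha\colon\Gamma'\to\Gamma$, and they preserve the numbering of the half-edges of each core.

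It remains to expand the excess factor. On an edge from a core to a cap, only the $\psi$ class of the cap contributes, by \eqref{eq:core}. On the three edges at a buffer, only the $\psi$ classes of the buffer contribute, because $\varepsilon$ is supported in degree $3$. Therefore
\[
\rho_\Gamma(x^+)=\pm\,\varepsilon(\psi_1\psi_2\psi_3)^m\Big(\sum_{\alpha\colon\Gamma'\to\Gamma}\alpha_*\bar x\Big)\otimes\gamma^{\otimes m}\otimes\bigotimes_{\text{caps}}\psi ,
\]
where $\bar x$ is the image of $x$ in $B_{\Gamma'}$ and the sign depends only on $m$ and $r$. The factors outside the parentheses are nonzero, by Lemma~\ref{le:integrals} applied to $B$. The sum over $\alpha$ is empty unless $\Gamma'\cong\Gamma$, and in that case it is injective on coinvariants. So a linear relation among the $x_i^+$ forces the same relation in $W_g$.
\end{proof}

\subsection*{Cutting a basis}

The \emph{branch} $T_e$ of a rooted decorated tree $T$ at an edge $e$ is the side of $e$ away from the root, together with its decorations. It is rooted at its half of $e$, and its genus is smaller than that of $T$. The branches at the edges of the root vertex are the \emph{children} of $T$.

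Choose a set $\mathcal T$ of decorated trees which gives a basis of $B_{g,1}$ for every $g$, and which contains all branches of its members. This is possible by induction on $g$, since the trees whose children lie in $\mathcal T$ span $B_{g,1}$.

A \emph{cut} of $T$ is a set $C$ of edges. Let $\Gamma$ be obtained from $T$ by contracting the other edges. The pieces into which $C$ divides $T$ define an element of $A_\Gamma$, and we write $\langle T,C\rangle$ for its image in $W$. Call $e\in C$ \emph{topmost} if no other edge of $C$ lies between $e$ and the root.

\begin{definition}
The \emph{signature} of $(T,C)$ is defined recursively. It consists of the isomorphism class of $T$, together with the multiset of signatures of the pairs $(T_e,C\cap T_e)$ for the topmost edges $e\in C$.
\end{definition}

The signature determines $|C|$. It records which branches are cut off, but not where they were attached.

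\begin{lemma}\label{le:signature}
One can choose one pair $(T,C)$ for each signature with $T\in\mathcal T$ so that the classes $\langle T,C\rangle$ are linearly independent in $W$.
\end{lemma}

\begin{proof}
Suppose that the choice has been made in genus less than $g$, and extend the chosen classes to a basis of each $W_{g'}$, $g'<g$. For each signature in genus $g$ pick a representative whose topmost branches, with their cuts, are among the pairs already chosen. This can be arranged by changing the cut inside those branches, which does not change the signature.

Separating the root vertex of $\Gamma$ from its children identifies $W_g$ with the genus $g$ part of
\[
\bigoplus_{g_0,s}\big(B_{g_0,1+s}\otimes W^{\otimes s}\big)_{\mathfrak S_s}.
\]
This is a direct sum of subspaces indexed by the multisets of basis elements of smaller genus. Each chosen class lies in the summand indexed by its topmost branches. Chosen pairs in the same summand have the same multiset of signatures, so their trees $T$ are distinct. The gluing map $W_g\to B_{g,1}$ sends their classes to distinct members of the basis $\mathcal T$. They are therefore independent.
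\end{proof}

\subsection*{Counting cuts}

Fix $0<t\leq1$, and set $\omega(T)=\sum t^{|C|}$, where the sum has one term for each signature of a cut of $T$.

\begin{lemma}\label{le:count}
For every $\delta>0$ there is a constant $c>0$ with the following property. For $g\gg0$, all but at most $e^{\delta g}$ of the rooted decorated trees of genus $g$ and degree at most $3g-2$ satisfy $\omega(T)\geq e^{cg}$.
\end{lemma}

\begin{proof}
If $T_1,\dots,T_s$ are pairwise non-isomorphic children of $T$, then
\begin{equation}\label{eq:omega}
\omega(T)\geq(1+t)\,\omega(T_1),\qquad\omega(T)\geq\prod_{j=1}^st\,\omega(T_j).
\end{equation}
For the first inequality, take the cuts of $T_1$, with and without the edge leading to $T_1$. For the second, cut the edges leading to all the $T_j$, and cut each $T_j$ arbitrarily. In both cases different choices of signatures give different signatures.

The height of $T$ is the greatest distance of a vertex from the root vertex. Choose $H$ with $t^2(1+t)^H\geq(1+t)^2$, and call $T$ \emph{tall} if its height is at least $H$. Set $\nu(T)=0$ if $T$ is not tall. If $T$ is tall, set $\nu(T)=1+\sum_{j=1}^s\nu(T_j)$, where $T_1,\dots,T_s$ represent the isomorphism classes of its tall children. We claim that
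\[
t^2\omega(T)\geq(1+t)^{\nu(T)+1}\qquad\text{for tall $T$.}
\]
The first inequality in \eqref{eq:omega} gives $\omega(T)\geq(1+t)^H$, which settles the case $s=0$. It also settles $s=1$, by induction. For $s\geq2$ the second inequality and induction give
\[
t^2\omega(T)\geq\prod_jt^2\omega(T_j)\geq(1+t)^{\nu(T)-1+s}.
\]
This proves the claim. In particular $\omega(T)\geq(1+t)^{\nu(T)}$ for all $T$.

It remains to show that few trees have small $\nu$. Let $|T|$ be the sum of the genus, the number of vertices and the degrees of the monomials. The trees in the statement have $|T|\leq4g$. For the count we drop the stability condition. Let $F_j(z)=\sum z^{|T|}$, summed over the trees of height at most $j$. Then
\[
F_0(z)=\frac z{(1-z)^2}\prod_{l\geq1}\frac1{1-z^l},\qquad
F_{j+1}(z)=F_0(z)\exp\sum_{l\geq1}\frac{F_j(z^l)}{l(1-z^l)} .
\]
Indeed, a tree is a decorated root vertex together with a multiset of children, each with an exponent of $\psi$ on the root's half of its edge. By induction every $F_j$ converges for $0\leq z<1$.

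Fix $z<1$ with $z^{-4}<e^{\delta/2}$, and put $M=z^{-1}\prod_l(1-z^l)^{-1}$. A tall tree $T$ is determined by three data: the tree $T_0$ of height at most $H$ left after deleting its tall children; the list $T_1,\dots,T_s$ above; and for each $j$, the nonempty multiset $\mu_j$ of exponents of $\psi$ with which copies of $T_j$ are attached. Moreover
\[
|T|\geq|T_0|+\sum_{j=1}^s\Big(|T_j|-1+\sum_{a\in\mu_j}(a+1)\Big).
\]
Let $G_i=\sum z^{|T|}y^{\nu(T)}$, summed over the tall trees of height at most $i$. Then
\[
G_{i+1}\leq y\,F_H(z)\sum_{s\geq0}(MG_i)^s .
\]
Choose $0<y<1$ with $4MF_H(z)y\leq1$. By induction $G_i\leq1/(2M)$ for all $i$. So the number of trees with $|T|\leq4g$ and $\nu(T)\leq\eta g$ is at most $(F_H(z)+1)z^{-4g}y^{-\eta g}$. For small $\eta>0$ and large $g$ this is less than $e^{\delta g}$. Take $c=\eta\log(1+t)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}(\ref{part:strict})]
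Let $\ell(x)=\alpha+\beta x$ be a supporting line of $\phi_A$ at $\theta$, and set $t=\min(1,e^{-\alpha u-\beta v})$. Fix $g$ and $k\leq3g-2$, and let $\mathcal T_g^k\subset\mathcal T$ be the basis of $B^k_{g,1}$. Let $s_m$ be the number of signatures with $T\in\mathcal T^k_g$ and $|C|=m$; here $m\leq k$. By Lemmas~\ref{le:signature} and~\ref{le:insert}, and by \eqref{eq:upper},
\[
s_m\leq\dim A^{k+vm}_{g+um,1}\leq t^{-m}e^{\alpha g+\beta k+o(g)},
\]
uniformly in $k$ and $m$. Summing over $m$ gives
\[
\sum_{T\in\mathcal T^k_g}\omega(T)=\sum_ms_mt^m\leq e^{\alpha g+\beta k+o(g)}.
\]
By Lemma~\ref{le:count}, for every $\delta>0$ there is therefore a constant $c>0$ with
\begin{equation}\label{eq:gap}
\dim B^k_{g,1}\leq e^{\delta g}+e^{g\,\ell(k/g)-cg+o(g)}\qquad\text{uniformly in $k$.}
\end{equation}
Take $\delta=\phi_A(\theta)/2$, which is positive, and let $k/g\to\theta$. We obtain $\phi_B(\theta)\leq\max\{\phi_A(\theta)/2,\ \phi_A(\theta)-c\}$.
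\end{proof}

\begin{remark}\label{rem:uniform}
The functions $\phi_A$ and $\phi_B$ are continuous, and the limits in part (\ref{part:exists}) hold along every sequence with $k/g\to\theta$. By compactness of $[\epsilon,2-\epsilon]$ there is a constant $c>0$ such that $\dim B^k_{g,n}\leq e^{-cg}\dim A^k_{g,n}$ for $g\gg0$ and $\epsilon g\leq k\leq(2-\epsilon)g$. Each of the two remaining propositions is thus reduced to finding one nonzero element of a kernel.
\end{remark}

\section{Failure of Poincar\'e duality}\label{sec:duality}

\begin{proof}[Proof of Proposition~\ref{prop:duality}]
Petersen proves in \cite{Pet} that the $\lambda_2$ pairing on $RH^*(\Mct28)$ is degenerate, and that the even cohomology of $\Mbar2n$ is tautological for $n<20$. Let $x\neq0$ be a homogeneous element of the kernel of the pairing, and let $\bar x$ be a tautological extension of $x$ to $\Mbar28$. Then $\lambda_2\bar x$ pairs to zero with all tautological classes, and hence with all of $H^*(\Mbar28)$. So $\lambda_2\bar x=0$, and $x$ lies in the kernel of $RH^*(\Mct28)\to N_{2,8}$. Now apply Remark~\ref{rem:uniform}.
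\end{proof}

\begin{remark}
The total dimensions obey the same estimate: $\dim N_{g,0}\leq e^{-cg}\dim RH^*(\mathcal M_g^{\mathrm{ct}})$ for $g\gg0$. For $A=RH$, all the points \eqref{eq:points} lie over $(0,2)$. So \eqref{eq:upper} for $n=1$, and with it \eqref{eq:gap}, holds for the constant function $\ell=\sup\phi_A$. It suffices to sum over $k$ and use \eqref{eq:forget}.
\end{remark}

\section{Failure of completeness}\label{sec:pixton}

We need a relation which is not one of Pixton's even after restriction to compact type. The counterexamples of \cite{OAI,CKP} are stated for $\Mbar{g}{n}$, so we construct one directly. It is an exterior power of a class of Gross--Schoen type (\cite{GS}), a shape suggested by the $3\binom g3$ markings in \cite{OAI}. A high power vanishes in cohomology for dimension reasons. To see that it survives in $P$, we evaluate tautological classes in a formal model of a surface bundle with monodromy in the Torelli group. The description of tautological classes through the Johnson homomorphism goes back to Morita and Kawazumi (\cite{KM}). Throughout this section $g=20$.

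\subsection*{The model}

Let $V$ have a symplectic basis $a_1,b_1,\dots,a_{20},b_{20}$, and let $L$ be the span of the $a_i$. Let $E$ be a graded-commutative algebra and $\mu\in E^1\otimes\Lambda^3L$. Define a graded-commutative $E$-algebra
\[
F=E\otimes(\Qq\oplus V\oplus\Qq p),\qquad\deg V=1,\quad\deg p=2,
\]
by the rules $pV=0$, $p^2=0$ and
\begin{equation}\label{eq:product}
v\,w=\langle v,w\rangle\,p+\mu(v,w)\qquad(v,w\in V).
\end{equation}
Here $\mu(v,w)\in E^1\otimes L$ is the contraction of $\mu$ with $v$ and $w$. Since $L$ is isotropic, both bracketings of a product of three vectors equal their full contraction with $\mu$, multiplied by $p$. So $F$ is associative.

The coefficient of $p$ defines a trace $\int\colon F\to E$, whose pairing is perfect. Let $F_n$ be the $n$-th graded tensor power of $F$ over $E$. For a partition $\Pi$ of $\{1,\dots,n\}$, let $\Delta_{\Pi*}\colon F_{|\Pi|}\to F_n$ be the adjoint of multiplication within the blocks. In particular we obtain diagonal classes
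\[
\Delta_{ij}=p_i+p_j+\Omega_{ij}\in F_n ,
\]
where $\Omega\in V\otimes V$ is, up to sign, the symplectic tensor. Set $K_i=38\,p_i$. Since $\mu(a_i,b_i)=0$, multiplication $F_2\to F$ sends $\Delta_{12}$ to $-K$.

Let $\Srt_n$ be the quotient ring of $S_{20,n}$ in which trees with no vertex of genus $20$ are set to zero, and all cohomological relations are imposed at the rational vertices. Let $D_I$ be the divisor with a rational tail carrying the markings $I$, and put
\[
K_i=\psi_i-\sum_{I\ni i}D_I,\qquad\Delta_{ij}=\sum_{I\ni i,j}D_I .
\]
Let $\xi_\Pi$ be the gluing map which attaches one rational tail for each block of $\Pi$ with at least two elements, and let $[i]$ be the block of $i$. The standard divisor relations in genus zero give
\begin{equation}\label{eq:pullback}
\xi_\Pi^*K_i=K_{[i]},\qquad
\xi_\Pi^*\Delta_{ij}=\begin{cases}\Delta_{[i][j]}&\text{if }[i]\neq[j],\\-K_{[i]}&\text{if }[i]=[j].\end{cases}
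\end{equation}
For $j\geq1$, choose a symmetric representative $\tilde\kappa_j\in\Srt_n$ of the pullback of $\kappa_j$ from $\mathcal M_{20}$, of the form $\kappa_j-\sum_i\psi_i^j$ plus boundary terms. The change of variables from $\psi,\kappa$ to $K,\tilde\kappa$ is triangular with respect to the boundary, so
\[
\Srt_n=\bigoplus_\Pi\xi_{\Pi*}\Big(\Qq[K,\tilde\kappa]\otimes\bigotimes_{I\in\Pi,\ |I|\geq2}H^*(\Mbar{0}{|I|+1})\Big).
\]
Define a linear map $q\colon\Srt_n\to F_n$ by
\[
q\Big(\xi_{\Pi*}\big(f(K,\tilde\kappa)\otimes\textstyle\bigotimes_Iy_I\big)\Big)=\Big(\prod_I\int y_I\Big)\,\Delta_{\Pi*}f(K,0).
\]
This imitates the pushforward from $\Mrt{20}{n}$ to the $n$-th fiber power of the universal curve. The map $q$ is $\mathfrak S_n$-equivariant and natural in $(E,\mu)$. It satisfies
\begin{gather}
q\big(\xi_{\Pi*}(x\otimes\textstyle\bigotimes_Iy_I)\big)=\big(\prod_I\int y_I\big)\,\Delta_{\Pi*}q(x),\label{eq:qglue}\\
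q(K_i\,x)=K_i\,q(x),\qquad q(\Delta_{ij}\,x)=\Delta_{ij}\,q(x).\label{eq:qlinear}
\end{gather}
The first equation is immediate from the definition. For the others, note that multiplication within the blocks of $\Pi$ obeys the same rules \eqref{eq:pullback}. By the projection formula and \eqref{eq:qglue}, we may therefore assume $x=f(K,\tilde\kappa)$. The case of $K_i$ is then clear. In $\Delta_{ij}x$ only $D_{\{i,j\}}$ contributes to $q$, since the other tails have positive dimension, and it contributes $\Delta_{ij}f(K,0)$.

\begin{lemma}\label{le:bundle}
If $x\in\Srt_n$ vanishes in $H^*(\Mrt{20}{n})$, then $q(x)$ has no component of $E$-degree $k\leq6$.
\end{lemma}

\begin{proof}
By naturality we may take for $E$ the exterior algebra on the dual of $\Lambda^3L$, with its canonical $\mu$. The component in question is then a $GL(L)$-equivariant linear map
\[
\Lambda^k(\Lambda^3L)\to(\Qq\oplus V\oplus\Qq p)^{\otimes n}.
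\]
Put $u_j=a_{3j-2}\wedge a_{3j-1}\wedge a_{3j}$. The orbit of $u_1\wedge\dots\wedge u_k$ spans the source, because $GL(L)$ is dense in $\operatorname{End}(L)$. So it suffices to show that $q(x)=0$ when $E=H^*((S^1)^k)=\Lambda(t_1,\dots,t_k)$ and $\mu=\sum c_jt_ju_j$, for some nonzero constants $c_j$.

Choose $k$ disjoint subsurfaces of genus $3$, each with one boundary circle, in a surface of genus $20$. Let the $j$-th one carry the handles $3j-2$, $3j-1$ and $3j$, spanning $V_j\subset V$. The Johnson homomorphism maps the Torelli group of this subsurface onto a lattice in $\Lambda^3V_j$, and it is computed by the triple cup product on the mapping torus (\cite{Joh}). Choose an element $f_j$ whose image is a nonzero multiple of $u_j$. The $f_j$ commute, and define a surface bundle $X\to(S^1)^k$.

We check that $H^*(X)=F$. Let $p$ be the class of a constant section outside the subsurfaces. Then $p^2=0$. Collapsing the complement of the $j$-th subsurface maps $X$ to the three-dimensional mapping torus of $f_j$. We lift $V_j$ to $H^1(X)$ by pulling back the classes which vanish on the section of that mapping torus. Handles outside the subsurfaces are treated in the same way, with trivial monodromy. Then $pV=0$, and classes from different subsurfaces have disjoint supports. The product of two classes from $V_j$ is computed on the mapping torus, where it is given by \eqref{eq:product}.

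On $X$ the relative canonical class is minus the self-intersection of the diagonal, so it equals $38p$. Hence $\kappa_j=0$ on the base for $j\geq1$. It follows that $q(x)$ is obtained by pushing the cohomology class of $x$ forward to the fiber power of the universal curve, and restricting to the fiber power of $X$. So $q(x)=0$.
\end{proof}

From now on let $E$ be the exterior algebra on $\binom{10}3=120$ generators $t_{ijl}$, and let
\[
\mu=\sum_{1\leq i<j<l\leq10}t_{ijl}\;a_i\wedge a_j\wedge a_l .
\]

\begin{lemma}\label{le:model}
The map $S_{20,n}\to\Srt_n\xrightarrow{\,q\,}F_n$ factors through $P_{20,n}$.
\end{lemma}

\begin{proof}
Give $a_1,\dots,a_{10}$ weight $1$, give $b_1,\dots,b_{10}$ weight $-1$, give each $t_{ijl}$ weight $-3$, and give the other basis elements weight $0$. All the structure maps preserve weight, so $q(x)$ has weight zero. Thus a monomial of $E$-degree $k$ in $q(x)$ has at least $3k$ tensor factors among $a_1,\dots,a_{10}$. This has two consequences.

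First, such a monomial has total degree at most $k+2n-3k\leq2n$. So $q$ vanishes on classes of degree greater than $n$.

Second, let $x$ be one of Pixton's relations whose indices at the markings all lie in $\{0,1\}$. Then $x$ is invariant under a subgroup $\mathfrak S_{n_0}\times\mathfrak S_{n_1}$ with $n_0+n_1=n$. The vectors of $V$ are odd, so each basis vector occurs at most twice in a monomial of $q(x)$. This forces $3k\leq20$. Since $x$ vanishes in cohomology, Lemma~\ref{le:bundle} gives $q(x)=0$.

We finish by induction on $n$. A defining relation of $P_{20,n}$ which is pushed forward from a tree with an edge is either zero in $\Srt_n$, or is killed by \eqref{eq:qglue} and induction. Apart from the classes of high degree, the remaining relations have the form $x\prod\psi_i^{e_i}$, with $x$ as in the previous paragraph. The difference $\prod\psi_i^{e_i}-\prod K_i^{e_i}$ is a sum of boundary classes. Its product with $x$ is a sum of defining relations pushed forward from the boundary, because these relations are preserved by $\xi_\Gamma^*$. Hence
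\[
q\big(x\textstyle\prod\psi_i^{e_i}\big)=q\big(x\prod K_i^{e_i}\big)=\prod K_i^{e_i}\cdot q(x)=0 .\qedhere
\]
\end{proof}

\subsection*{The relation}

\begin{proof}[Proof of Proposition~\ref{prop:pixton}]
By Remark~\ref{rem:uniform} it suffices to show that the map $P_{20,361}\to RH^*(\Mct{20}{361})$ is not injective. Label the markings $*,1,\dots,360$.

Let $\mathcal J\to\Mct{20}{1}$ be the universal Jacobian of multidegree zero. Normalize the Poincar\'e bundle along the marking $*$. On the fiber product of the universal curve with $\mathcal J^3$, let $\zeta_1,\zeta_2,\zeta_3$ be the first Chern classes of the three Poincar\'e bundles. Let $Z\in H^4(\mathcal J^3)$ be the pushforward of $\zeta_1\zeta_2\zeta_3$. On a fiber $C\times J^3$, each $\zeta_i$ lies in $H^1(C)\otimes H^1(J^3)$, so their product is zero. Thus $Z$ lies in the first step of the Leray filtration over $\Mct{20}{1}$.

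Pull $Z$ back to $\mathcal J^{360}$ along the $120$ consecutive triples of factors. The product of these pullbacks lies in step $120$ of the Leray filtration. The base has real dimension $116$, so the product is zero. The divisors $(i)-(*)$, twisted to multidegree zero, define a morphism $\Mct{20}{361}\to\mathcal J^{360}$. Pulling back along it gives classes $z_1,\dots,z_{120}$ with
\begin{equation}\label{eq:relation}
z_1z_2\cdots z_{120}=0\quad\text{in }H^*(\Mct{20}{361}).
\end{equation}

We now write the $z_j$ as tautological classes. Let $0$ be the extra marking on the universal curve $\pi\colon\Mct{20}{362}\to\Mct{20}{361}$. Then $z_1=\pi_*(\zeta_1\zeta_2\zeta_3)$, and similarly for the other triples. Modulo tautological classes on trees with no vertex of genus $20$, we have
\[
\zeta_i=\Delta_{0i}-\Delta_{0*}-\Delta_{*i}-K_* .
\]
Modulo the same classes, the pushforward is computed by the projection formula and the rules
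\[
\Delta_{0i}\Delta_{0j}=\Delta_{0i}\Delta_{ij},\qquad\Delta_{0i}^2=-K_i\Delta_{0i},\qquad\pi_*\Delta_{0i}=1,\qquad\pi_*1=0 ,
\]
of which the first two follow from \eqref{eq:pullback}. So $z_j$ has a lift $\tilde z_j\in S_{20,361}$ whose image in $\Srt_{361}$ is the polynomial in the classes $K$ and $\Delta$ given by these rules.

The same rules hold in the model, with $\pi_*$ replaced by the trace in the factor $0$. By \eqref{eq:qlinear}, $q(\tilde z_1)=\int_0\zeta_1\zeta_2\zeta_3$ and $q(\prod\tilde z_j)=\prod q(\tilde z_j)$. In the factor $*$, apply the algebra homomorphism $F\to E$ which kills $V$ and $p$. Then $\zeta_i$ becomes $\Delta_{0i}-p_0-p_i=\Omega_{0i}$. By \eqref{eq:product}, $\int_0\Omega_{01}\Omega_{02}\Omega_{03}$ is a nonzero multiple of $\mu$, viewed in $E^1\otimes V^{\otimes3}$. Hence $q(\prod\tilde z_j)$ becomes a nonzero multiple of $\mu^{\otimes120}$.

This tensor is the product of all the $t_{ijl}$, multiplied by a signed sum over the $120!$ orderings of the $120$ independent vectors $a_i\wedge a_j\wedge a_l$. It is therefore nonzero. By Lemma~\ref{le:model}, $\prod\tilde z_j$ is nonzero in $P_{20,361}$. By \eqref{eq:relation}, it is zero in cohomology.
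\end{proof}

Our argument uses that there are only exponentially many stable trees, so that each unit of genus spent on an insertion costs a bounded factor. The number of stable graphs grows factorially, and the same count does not apply to them.

\begin{question}
Does the kernel of the intersection pairing on $RH^*(\overline{\mathcal M}_g)$ have dimension $o\big(\dim RH^*(\overline{\mathcal M}_g)\big)$ as $g\to\infty$?
\end{question}

\end{document}
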